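\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathbf g}
\newcommand{\pr}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\si}{\sigma}
\newcommand{\ga}{\gamma}
\newcommand{\vt}{\vartheta}
\newcommand{\UU}{\mathcal U}
\newcommand{\YY}{\mathcal Y}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\NN}{\mathcal N}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\CC}{\mathcal C}
\newcommand{\cA}{\mathcal A}
\newcommand{\sG}{\mathsf G}
\newcommand{\sh}{\mathsf h}
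\newcommand{\sk}{\mathsf k}
\newcommand{\Dm}{\langle D\rangle^{-1}}

\begin{document}
\title{The Einstein vacuum equations below $L^2$ curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the time of existence of a classical solution of the Einstein vacuum equations is controlled by the $H^s\times H^{s-1}$ norm of its initial data $(g,k)$ for every $s>23/12$. Geometrically, it depends only on a lower bound for the volume radius and on the $L^p$ norms of the curvature, of $\nabla k$ and of $|k|^2$, for any $p\in(36/19,2]$. The data need not be maximal or asymptotically flat. Thus the exponent $2$ in the bounded $L^2$ curvature theorem of Klainerman, Rodnianski and Szeftel is not optimal.

The proof makes no use of the eikonal equation. We work in a parabolic gauge and use Strichartz estimates with a loss of derivatives. The loss is recovered by a trilinear estimate based on a double null structure of the equations.
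\end{abstract}
\maketitle

\section{Introduction}

\subsection{Initial value problem}
An initial data set for the Einstein vacuum equations $\mathbf{Ric}(\g)=0$ is a Riemannian $3$-manifold $(\Sigma,g)$ with a symmetric $2$-tensor $k$ such that
\begin{equation}\label{const}
R_{scal}-|k|^2+(\operatorname{tr}k)^2=0,\qquad \nabla^jk_{ij}-\nabla_i\operatorname{tr}k=0.
\end{equation}
Smooth data have a unique maximal globally hyperbolic development \cite{CBG}. We ask which norms of the data bound its size from below. Energy estimates show that the $H^s\times H^{s-1}$ norm does so for $s>5/2$ \cite{HKM}. The scale invariant exponent is $s=3/2$.

\subsection{Beyond bounded $L^2$ curvature}
Klainerman, Rodnianski and Szeftel \cite{KRS} reached $s=2$. For maximal, asymptotically flat data they bounded the time of existence in terms of $\|\mathrm{Ric}\|_{L^2}$, $\|\nabla k\|_{L^2}$ and the volume radius. Their proof needs regular null hypersurfaces, and these require $L^2$ curvature. For this reason they conjectured that $s=2$ is sharp \cite[Section 1.2]{KRS}.

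We show that it is not: the time of existence is controlled for all $s>23/12$. We also obtain local developments of rough data in this range. We do not reach $s=3/2$, and we do not prove uniqueness for rough data.

\subsection{Brief history}
Strichartz estimates for rough metrics were developed by Bahouri and Chemin \cite{BC} and Tataru \cite{Ta}. They led to the range $s>2$ \cite{KR,ST,W}. That range is sharp for general quasilinear wave equations \cite{Li}, and for the Einstein equations in wave coordinates \cite{EL}. After \cite{KRS}, Czimek \cite{Cz2} localized the $L^2$ theorem for maximal data, and Czimek and Graf \cite{CG} treated a spacelike-characteristic problem. Chen and Wu \cite{CW} used mean curvature flow to construct maximal foliations from data with small mean curvature. To our knowledge no result for general data was known below $s=2$.

Closest in method are two works on the timelike minimal surface equation, where the threshold of \cite{ST} has been crossed. Ai, Ifrim and Tataru \cite{AIT} combine Strichartz estimates with loss and energies corrected by normal forms, built inductively over dyadic scales. Moschidis and Rodnianski \cite{MR} combine Strichartz estimates with loss and a smoothing geometric gauge. We owe our general plan to these papers. Exposing a null structure by a transverse projection goes back to Klainerman and Machedon \cite{KM} and is central in \cite{KRS}. Normal forms are due to Shatah \cite{Sh}, and frequency envelopes to Tao \cite{Tao}. No estimate from \cite{KRS} or its companion papers is used.

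\section{Statement of the main results}

\subsection{Parabolic foliations}
We write
\[
\g=-n^2dt^2+g_{ij}(dx^i+\beta^idt)(dx^j+\beta^jdt),\qquad G=(g,n,\beta),
\]
and let $G_*=(\delta,1,0)$ be the flat value. Let $T$ be the future unit normal to the slices and $k_{ij}=-\g(\mathbf D_iT,\pr_j)$. Set $\tau=\operatorname{tr}_gk$ and $V^i=g^{ab}\Gamma^i_{ab}$, where $\Gamma$ denotes the Christoffel symbols of $g$. On $\R^3$ our gauge is
\begin{equation}\label{gauge}
n=1-\Dm\tau,\qquad \beta=\Dm V,\qquad \langle D\rangle=(1-\Delta)^{1/2},
\end{equation}
with $\Delta$ the flat Laplacian. It imposes no condition on the data.

\subsection{Main theorem}
Let $r_{vol}(\Sigma,1)$ be the infimum of $r^{-3}|B_r(P)|$ over $P\in\Sigma$ and $r\le1$. Let $\KK=\{(t,x):t\ge0,\ |x|+2t<1\}$, with time slices $\KK_t$.

\begin{theorem}[Main theorem]\label{main}
Let $36/19<p\le2$, $s=7/2-3/p$ and $C_*\ge1$. There is $r_0=r_0(p,C_*)>0$ with the following property. Let $(\Sigma,g,k)$ be a smooth complete initial data set with
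\[
\|\mathrm{Ric}\|_{L^p}+\|\nabla k\|_{L^p}+\|k\|_{L^{2p}}\le C_*,\qquad r_{vol}(\Sigma,1)\ge 1/C_*,
\]
and let $(\mathcal M,\g)$ be its maximal future development. For every $P\in\Sigma$ there is an embedding $\iota:\KK\to\mathcal M$, with $\iota(0)=P$ and $\iota(\KK_0)\subset\Sigma$, such that the metric $r_0^{-2}\iota^*\g$ satisfies
\[
\|G-G_*\|_{L^\infty(\KK)}+\sup_t\|(\pr_{t,x}G,k)\|_{H^{s-1}(\KK_t)}\le10^{-2}.
\]
In particular a timelike curve of length $r_0/4$ issues from each point of $\Sigma$.
\end{theorem}

\begin{remark}
For maximal data $|k|^2=R_{scal}$, so the data of \cite{KRS} fall under the case $p=2$. Our bounds hold in the foliation \eqref{gauge} instead of a maximal one. For $p=2$ they give $L^2$ bounds on the space-time curvature, by the Gauss and Codazzi equations.
\end{remark}

\subsection{Reduction to small initial data}
From now on $23/12<s\le2$. Let $\mathbb B=\{|x|<2\}$.

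\begin{theorem}[Main theorem, version 2]\label{main2}
There is $\ep_0=\ep_0(s)>0$ such that every smooth initial data set on $\overline{\mathbb B}$ with $\|g-\delta\|_{H^s(\mathbb B)}+\|k\|_{H^{s-1}(\mathbb B)}\le\ep_0$ has a smooth development on $\KK$. For $s\le s'<3$ it satisfies
\[
\|G-G_*\|_{L^\infty}+\sup_t\|(\pr_{t,x}G,k)\|_{H^{s'-1}(\KK_t)}\les_{s'}\|g-\delta\|_{H^{s'}(\mathbb B)}+\|k\|_{H^{s'-1}(\mathbb B)}.
\]
\end{theorem}

\begin{corollary}\label{rough}
Let $(g,k)\in H^s_{loc}\times H^{s-1}_{loc}$ satisfy \eqref{const}. Near each point these data have a development with $(\pr G,k)\in C_tH^{s-1}$ which solves the evolution and constraint equations in the sense of distributions. It is a limit of smooth vacuum metrics.
\end{corollary}

To deduce Theorem \ref{main} we use the following form of the harmonic radius theorem \cite[Theorem 5.4]{Pe}. Let $p>3/2$ and $\eta>0$. For $r_0$ small in terms of $p,C_*,\eta$, each $P\in\Sigma$ is the center of a chart on $\mathbb B$ in which $\|r_0^{-2}g-\delta\|_{W^{2,p}(\mathbb B)}\le\eta$. The rescaled $k$ has $W^{1,p}(\mathbb B)$ norm $\les C_*(r_0^{2-3/p}+r_0^{1-3/(2p)})$. Moreover $W^{2,p}\times W^{1,p}\subset H^s\times H^{s-1}$, and $p>36/19$ means $s>23/12$. So Theorem \ref{main2} applies, and its development embeds in $\mathcal M$ by \cite{CBG}.

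We next pass to $\R^3$. Put $U=(\pr g,k)$, where $\pr$ always denotes spatial derivatives. Call data on $\R^3$ \emph{regular} if $g-\delta\in L^6$ and $U\in H^\infty$. Call a solution regular if it is smooth in $t$ with values in this class. The next lemma is proved in the appendix.

\begin{lemma}\label{ext}
Data as in Theorem \ref{main2} agree on $\{|x|<3/2\}$ with a regular initial data set on $\R^3$ such that $\|U\|_{H^{s'-1}}\les\|g-\delta\|_{H^{s'}(\mathbb B)}+\|k\|_{H^{s'-1}(\mathbb B)}$ for $s\le s'<3$.
\end{lemma}

If $G$ is close to $G_*$, then $\KK$ is a development of $\KK_0$. It therefore suffices to prove the following.

\begin{theorem}[Main theorem, version 3]\label{main3}
Let $\ep>0$ be small in terms of $s$. Every regular initial data set with $\|U(0)\|_{H^{s-1}}\le\ep^2$ has a regular development on $[0,1]\times\R^3$ in the gauge \eqref{gauge}. For $s\le s'<3$ it satisfies
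\[
\|G-G_*\|_{L^\infty}+\sup_t\|(\pr_{t,x}G,k)(t)\|_{H^{s'-1}}\les_{s'}\|U(0)\|_{H^{s'-1}}.
\]
\end{theorem}

\subsection{Strategy of the proof}\leavevmode

\noindent\textbf{Step A (Gauge, section \ref{sec:simple}).} The quantities $\tau$ and $V$ solve parabolic equations of order one. Hence $\pr g$ and $k$ are transverse waves up to smoother terms.

\noindent\textbf{Step B (Strichartz estimates, section \ref{sec:str}).} At frequency $\la$ we bound $U$ in $L^2_tL^\infty_x$ by $\la^{9/4-s+}\le\la^{1/3}$. This is a third of a derivative short of what the classical energy estimate needs.

\noindent\textbf{Step C (Null structure, sections \ref{sec:half} and \ref{sec:null}).} After a transverse projection, the dangerous cubic terms in the energy identity vanish to second order when the three waves move in the same direction.

\noindent\textbf{Step D (Trilinear estimate, section \ref{sec:tri}).} Let $\om$ be the lowest of the three frequencies. At angles below $\om^{-1/6}$ the null structure recovers the loss. At larger angles we integrate by parts in time, which produces quartic terms. These can be estimated directly unless the fourth wave has frequency above roughly $\om^{3/2}$. In that case they are again null trilinear forms, in which the wave of frequency $\om$ acts as a small weight. We therefore estimate all weighted forms at once and absorb these terms.

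\section{The Einstein equations in the parabolic gauge}

\subsection{Notations}
The letters $\la,\mu,\nu,\om$ denote dyadic numbers $\ge1$. Let $P_{\le\nu}=\phi(D/\nu)$, where $\phi$ is radial, equal to $1$ for $|\xi|\le1$ and supported in $|\xi|\le2$. Put $P_1=P_{\le1}$ and $P_\la=P_{\le\la}-P_{\le\la/2}$ for $\la\ge2$. We write $u_\la$, $u_{\le\nu}$ for these projections, $u_{\ll\la}=\phi(2^{10}D/\la)u$, and $S_yu(x)=u(x-y)$. The letter $F$ in $F(G)$ stands for a smooth function.

A \emph{symbol at frequencies} $\la_1,\dots,\la_N$ is a function $m(\sG,\xi_1,\dots,\xi_N)$, defined for $\sG$ near $G_*$ and $|\xi_a|\sim\la_a$, with bounded derivatives of all orders in $\sG$ and $\xi_a/\la_a$. Cutoffs to these annuli are understood. It acts by
\[
m(G,D)(u_1,\dots,u_N)(x)=\int K(G(x),z)\prod_au_a(x-z_a)\,dz,
\]
where the inverse Fourier transform $K$ of $m$ decays rapidly in $\la_az_a$. Such operators obey H\"older's inequality. For $N=1$ we have $\|[m(G,D),A]\|_{L^2\to L^2}\les\la^{-1}\|\pr A\|_{L^\infty}$. After a cutoff in $\sG$ we may also expand $m=\sum_le^{il\cdot\sG}m_l(\xi)$ with rapidly decreasing coefficients. All our constants grow at most polynomially in $l$ and $\la_az_a$, so these sums and integrals always converge.

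\subsection{Main equations}
Let $D_t=\pr_t-\beta^a\pr_a$ and $V_j=g_{ja}V^a$. We use the $3+1$ equations
\begin{align}
D_tg_{ij}&=-2nk_{ij}+2g_{a(i}\pr_{j)}\beta^a,\label{eqg}\\
D_tk_{ij}&=-\nabla_i\nabla_jn+n(\mathrm{Ric}_{ij}+\tau k_{ij}-2k_{ia}k^a_j)+2k_{a(i}\pr_{j)}\beta^a,\notag
\end{align}
and the identity
\[
\mathrm{Ric}_{ij}=-\tfrac12g^{ab}\pr_a\pr_bg_{ij}+\nabla_{(i}V_{j)}+g^{ab}g^{cd}(\pr_ag_{ic}\pr_bg_{jd}-\Gamma_{iac}\Gamma_{jbd}).
\]
Together they give
\begin{equation}\label{eqk}
D_tk_{ij}=-\tfrac12ng^{ab}\pr_a\pr_bg_{ij}+nQ_{ij}+\pr_{(i}(nV_{j)}-\pr_{j)}n)+E_{ij},
\end{equation}
where
\begin{multline}\label{Q}
Q_{ij}=g^{cd}\big(\tfrac12g^{ab}\pr_ag_{ic}\pr_bg_{jd}-2k_{ic}k_{jd}\big)\\
+\tfrac12g^{ab}g^{cd}\big(\pr_ag_{ic}\pr_jg_{bd}+\pr_ig_{ac}\pr_bg_{jd}-\pr_ag_{ic}\pr_dg_{jb}-\tfrac12\pr_ig_{ac}\pr_jg_{bd}\big).
\end{multline}
We write $\QQ$ for any finite sum of terms $F(G)uv$ with $u,v$ components of $(\pr G,k)$. The term $E$ is such a sum in which $u$ is always one of $\pr n,\pr\beta,\tau,V$.

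The constraints give the first two of the identities
\begin{equation}\label{div}
\begin{gathered}
g^{ab}\pr_a\pr_b\log\det g=2\pr_aV^a+\QQ,\qquad g^{ab}\pr_ak_{bc}=\pr_c\tau+\QQ,\\
g^{ab}\pr_ag_{bc}=V_c+\tfrac12\pr_c\log\det g,
\end{gathered}
\end{equation}
and the third is the definition of $V$. We also have $D_t\tau=-\Delta_gn+n|k|^2$. Differentiating $V$ in time and using the momentum constraint and \eqref{gauge}, we obtain
\begin{equation}\label{par}
\begin{aligned}
D_t\tau&=g^{ab}\pr_a\pr_b\Dm\tau+\QQ,\\
D_tV^i&=g^{ab}\pr_a\pr_b\Dm V^i-ng^{ia}\pr_a\tau+\QQ.
\end{aligned}
\end{equation}

\section{Strategy of the proof of Theorem \ref{main3}}

\subsection{Classical local existence}
\begin{proposition}\label{local}
There is $c>0$ such that regular data with $\|G-G_*\|_{L^\infty}\le c$, where $n,\beta$ are given by \eqref{gauge}, have a regular development in this gauge for a short time.
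\end{proposition}
\begin{proof}
The classical theory in wave coordinates \cite{HKM} gives a vacuum metric $\tilde\g$ on a slab about $t=0$. It equals $-dt^2+g$ at $t=0$, and $\tilde\g-\tilde\g|_{t=0}$ is smooth in $t$ with values in $H^\infty$. We look for embeddings $\Xi(t,x)=(t,x)+W(t,x)$ with
\[
\pr_t\Xi=nT+\beta^i\pr_i\Xi,\qquad W(0)=0,
\]
where $T,n,\beta$ are computed from $\Xi(t,\cdot)$ and \eqref{gauge}. This is an equation $\pr_tW=\mathcal F(t,W)$, with $\mathcal F$ smooth from a neighborhood of $0$ in $\R\times H^5$ to $H^4$. Its linearization at the origin differs from
\[
(W^0,W^i)\mapsto\big(\Delta\Dm W^0,\ \Delta\Dm W^i+\pr_iW^0\big)
\]
by an operator bounded by $Cc\|W\|_{H^5}+C'\|W\|_{H^4}$, with $C$ universal. The displayed triangular multiplier is sectorial on $H^4$ with domain $H^5$. For small $c$ the same holds for the linearization. This is the hypothesis of the local existence theorem for fully nonlinear parabolic equations \cite[Theorem 8.1.1]{Lu}. Spatial derivatives of $W$ solve the linearized equation, and its maximal $L^2$ regularity gives $W\in H^\infty$ by induction. The required metric is $\Xi^*\tilde\g$.
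\end{proof}

\subsection{Main bootstrap assumptions}
We may assume $U(0)\ne0$. Define
\[
a_\la=\sum_\mu\min\{(\mu/\la)^2,(\mu/\la)^{3/4}\}\,\|U_\mu(0)\|_{L^2}.
\]
Then $\|U_\la(0)\|_{L^2}\le a_\la\les\ep^2\la^{1-s}\le\ep^2\la^{-11/12}$, and
\begin{equation}\label{env}
\begin{gathered}
(\la/\mu)^2a_\la\le a_\mu\le(\la/\mu)^{3/4}a_\la\quad(\mu\ge\la),\\
\sum_\la\la^{2(s'-1)}a_\la^2\les\|U(0)\|_{H^{s'-1}}^2\quad(s\le s'<3).
\end{gathered}
\end{equation}
Consider a regular solution on $[0,T^*]$, $T^*\le1$. All mixed norms $L^aL^b=L^a_tL^b_x$ refer to this interval. For a large constant $C_0$ we assume that, for all $\la$,
\begin{equation}\label{boot}
\|U_\la\|_{L^\infty L^2}\le C_0a_\la,\qquad \|U_\la\|_{L^2L^\infty}\le\ep\la^{1/3}.
\end{equation}
Implicit constants may depend on $C_0$ and $s$, and $\ep$ is small in terms of them. Constants written $C$ do not depend on $C_0$.

\begin{proposition}\label{imp1}
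Under \eqref{boot}, $\|U_\la\|_{L^2L^\infty}\les\ep^2\la^{1/3}$.
\end{proposition}
\begin{proposition}\label{imp2}
Under \eqref{boot}, $\|U_\la\|_{L^\infty L^2}\le Ca_\la$.
\end{proposition}
\begin{proposition}\label{reg}
Under \eqref{boot}, each norm $\|U\|_{L^\infty H^m}$ is bounded in terms of $m$ and the data, independently of $T^*$.
\end{proposition}

\subsection{Proof of Theorem \ref{main3}}
Take a regular solution which cannot be extended, with lifespan $[0,T_{max})$. Since $a_\la\ge\la^{-2}a_1$, the best constants in \eqref{boot} are finite and continuous in $T^*$, and \eqref{boot} holds for small $T^*$. With $C_0=2C$, Propositions \ref{imp1} and \ref{imp2} give \eqref{boot} for all $T^*<\min(T_{max},1)$. If $T_{max}\le1$, Proposition \ref{reg} extends the solution to $t=T_{max}$, and Proposition \ref{local} continues it. The two pieces join smoothly because \eqref{gauge}, \eqref{eqg} and \eqref{eqk} determine all time derivatives. Hence $T_{max}>1$. The stated bounds follow from \eqref{env} and Lemma \ref{good} below. \qed

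\section{Simple consequences of the bootstrap assumptions}\label{sec:simple}

\subsection{Product estimates}
We say that $u\in\UU$ if, for all $\la$,
\[
\|u_\la\|_{L^\infty L^2}\les a_\la,\qquad\|u_\la\|_{L^2L^\infty}\les\ep\la^{1/3}.
\]
We say that $u\in\YY$ if in addition
\[
\|u_\la\|_{L^2L^2}\les\la^{-1/2}a_\la,\qquad\|u_\la\|_{L^1L^2}\les\la^{-2/3}a_\la.
\]
Bernstein's inequality gives
\begin{equation}\label{bern}
\|u_\la\|_{L^\infty L^\infty}\les\ep\la^{7/12}\quad(u\in\UU),\qquad\|u_\la\|_{L^1L^\infty}\les\ep\la^{-1/12}\quad(u\in\YY).
\end{equation}
A \emph{coefficient} is a bounded function $A$ with $\pr A\in\UU$. It satisfies, for $|y|\le1$,
\begin{equation}\label{coef}
\begin{gathered}
\|A-A_{\le\nu}\|_{L^2L^\infty}\les\ep\nu^{-2/3},\qquad\|\pr A_{\le\nu}\|_{L^2L^\infty}\les\ep\nu^{1/3},\\
\|S_yA-A\|_{L^2L^\infty}\les\ep|y|^{2/3}.
\end{gathered}
\end{equation}

\begin{lemma}\label{prod}
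Let $u,v\in\UU$ and let $A$ be a coefficient.
\begin{enumerate}
\item The function $r=(uv)_\la$ satisfies
\[
\|r\|_{L^2L^2}\les\ep\la^{1/3}a_\la,\qquad\|r\|_{L^\infty L^2}\les\ep\la^{7/12}a_\la.
\]
If $u\in\YY$, then also $\|r\|_{L^1L^2}\les\ep a_\la$.
\item Let $j\in\{0,1\}$ and let $M$ be $P_\la$ times a multiplier of order zero. The same bounds hold for $r=\la^{1-j}\big(M(A\pr^ju)-A_{\ll\la}\pr^jMu\big)$, the last one if $u\in\YY$ or $\pr A\in\YY$.
\item Multiplication by $A$ preserves $\UU$ and $\YY$. Smooth functions of coefficients are coefficients.
\end{enumerate}
\end{lemma}
\begin{proof}
For (1), decompose both factors dyadically and put the lower frequency in $L^\infty_x$. The high-high sums converge by \eqref{env}, since $3/4>7/12$. For the $L^1L^2$ bound use \eqref{bern}, unless $u$ is the higher factor of a high-low product. In that case use $L^2L^2\times L^2L^\infty$.

In (2), the part containing $A_{\ll\la}$ is a commutator, bounded by $\|\pr A_{\ll\la}\|_{L^\infty_x}$ times the $L^2_x$ norm of $u$ at frequency $\sim\la$. The rest consists of products $A_\mu\pr^ju_{\mu'}$ with $\la,\mu'\les\mu$. Both are estimated as in (1), with $v=\pr A$.

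The first claim of (3) follows from (2) and Bernstein's inequality. For the second, the last bound in \eqref{coef} passes to $F(A)$ and gives the $L^2L^\infty$ estimate. For the $L^\infty L^2$ estimate write $F(A)=F(A_{\le1})+\sum_{\mu\ge2}A_\mu m_\mu$ with $\|\pr^jm_\mu\|_{L^\infty}\les\mu^j$. Then $\|P_\la\pr(A_\mu m_\mu)\|_{L^2}\les\min\{\la/\mu,(\mu/\la)^3\}a_\mu$, and similarly for $F(A_{\le1})$. Sum using \eqref{env}.
\end{proof}

\subsection{Estimates for the gauge variables}
\begin{lemma}\label{good}
We have $\|G-G_*\|_{L^\infty}\les\|U(0)\|_{H^{s-1}}$, and $\pr_{t,x}F(G)\in\UU$ for smooth $F$. Moreover
\[
\tau,\ V,\ \pr_{t,x}n,\ \pr_{t,x}\beta,\ \pr\log\det g\in\YY,
\]
and $\|(\tau,V)_\la\|_{L^\infty L^2}\le Ca_\la$ for $\la\ge2$.
\end{lemma}
\begin{proof}
Sobolev embedding bounds $g-\delta$. By Lemma \ref{prod}, $Z=(\tau,V)\in\UU$. So $n$ and $\beta$ are coefficients close to $1$ and $0$, and $\pr_tg\in\UU$ by \eqref{eqg}.

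Let $\la\ge2$; for $\la=1$ the $\YY$ bounds are those of $\UU$. Apply $P_\la$ to \eqref{par} and use Lemma \ref{prod}. We obtain the flat system for $Z_\la$, with errors $O_{L^2}(\ep\la\|Z_\la\|_{L^2})$ and a source $r$ as in Lemma \ref{prod}(1). The flat system is triangular and dissipative. Hence an energy estimate for $C\|\tau_\la\|^2_{L^2}+\|V_\la\|^2_{L^2}$ gives
\begin{equation}\label{duh}
\|Z_\la(t)\|_{L^2}\le Ce^{-c\la t}\|Z_\la(0)\|_{L^2}+C\int_0^te^{-c\la(t-t')}\|r(t')\|_{L^2}\,dt'.
\end{equation}
Since $\|Z_\la(0)\|_{L^2}\le Ca_\la$, Young's inequality gives all the claims about $Z$, and so about $\pr n$ and $\pr\beta$. By \eqref{gauge} and \eqref{par}, $\|\pr_t(n,\beta)_\la\|_{L^2}\les\|Z_\la\|_{L^2}+\la^{-1}\|r\|_{L^2}$. This handles $\pr_tn$ and $\pr_t\beta$, the $L^2L^\infty$ bound following from the $L^2L^2$ bound. Finally apply $P_\la$ to the first equation in \eqref{div} and absorb the term containing $g^{ab}_{\ll\la}-\delta^{ab}$.
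\end{proof}

\section{Proof of Proposition \ref{imp1}}\label{sec:str}

We use the following case of \cite[Theorem 1.1]{Ta}.

\begin{theorem}[Tataru]\label{tataru}
Let $\mathsf P=\mathsf g^{\alpha\beta}\pr_\alpha\pr_\beta$ on $[0,T^*]\times\R^3$, $T^*\le1$, with $\mathsf g$ uniformly close to the Minkowski metric. Suppose $\|\pr^2_{t,x}\mathsf g\|_{L^1L^\infty}\le N^2$ with $N\ge1$. If $q>2$, $1/q+1/\tilde q=1/2$, and $u$ has spatial frequency $\sim\la$, then
\[
\|u\|_{L^qL^{\tilde q}}\les\la^{2/q-1}N^{1/q}\big(\|\pr_{t,x}u\|_{L^\infty L^2}+N^{-1}\|\mathsf Pu\|_{L^1L^2}\big).
\]
\end{theorem}

For bounded $\la$, Proposition \ref{imp1} follows from Bernstein's inequality, so let $\la$ be large. Apply $D_t$ to \eqref{eqg} and use \eqref{eqk}. This gives
\[
\big(-\pr_t^2+2\beta^a\pr_a\pr_t+(n^2g^{ab}-\beta^a\beta^b)\pr_a\pr_b\big)g=\sum F(G)\pr Y+\sum uv,
\]
with $Y\in\YY$ and $u,v\in\UU$. Extend the coefficients $A$ of this operator evenly and periodically in $t$. Mollify them at scale $\la^{-3/4}$ in $(t,x)$, with a kernel of compact Fourier support, and call the resulting operator $\mathsf P$. By \eqref{coef} and Lemma \ref{good}, its coefficients satisfy
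\[
\|\tilde A-A\|_{L^2L^\infty}\les\ep\la^{-1/2},\qquad\|\pr_{t,x}^2\tilde A\|_{L^1L^\infty}\les\ep\la.
\]
Lemma \ref{prod} now yields $\|\mathsf Pg_\la\|_{L^2L^2}\les\la^{1/2}a_\la$. Theorem \ref{tataru} with $N=\la^{1/2}$ and Bernstein's inequality give
\[
\la\|g_\la\|_{L^2L^\infty}\les\la^{3/2-1/(2q)}a_\la\les\ep^2\la^{5/2-1/(2q)-s}\le\ep^2\la^{1/3}
\]
for $q$ close to $2$, because $s>23/12$.

The same bound holds for $\pr_tg_\la$. If $T^*\le\la^{-1}$ this is Bernstein's inequality. Otherwise use
\[
\|\pr_tg_\la\|_{L^2L^\infty}\les\la\|g_\la\|_{L^2L^\infty}+\la^{-1}\|\pr_t^2g_\la\|_{L^2L^\infty}.
\]
Express $\pr_t^2g_\la$ through $\mathsf Pg_\la$, note that $\la^{-1}\|\mathsf Pg_\la\|_{L^2L^\infty}\les\la a_\la$, and absorb the term with the small coefficient $\tilde\beta$. Finally, by \eqref{eqg} and Lemma \ref{prod}, $k_\la$ is a bounded combination of the components of $\pr_{t,x}g_\la$ up to $O_{L^2L^\infty}(\la a_\la)$. As $\la a_\la\les\ep^2\la^{1/12}$, the proposition follows. \qed

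\section{The half-wave equations}\label{sec:half}

\subsection{A decomposition for $g$ and $k$}
Let $\Pi^g(\xi)$ be the $g$-orthogonal projection of symmetric $2$-tensors onto those with $g^{ab}\xi_a\Theta_{bc}=0$. Its kernel $\{\xi_{(i}X_{j)}\}$ does not depend on $g$. So $\Pi=\Pi^\delta$ satisfies $\Pi^g\Pi=\Pi^g$. For $\la\ge2$ put
\[
M=\Pi(D)P_\la,\quad\sh=Mg,\quad\sk=Mk,\quad\ell(x,\xi)=(|\xi|_{g})_{\ll\la},\quad\Lambda=\ell(x,D).
\]
Here and below, projections of symbols act in $x$. The half-waves are
\[
\psi^\si_\la=\sk+\tfrac{i\si}2\Lambda\sh,\qquad\si=\pm.
\]
They are complex conjugate, have frequency in $[\la/3,3\la]$, and obey the bounds in the definition of $\UU$.

At frequency $\la$ we write $u\simeq v$ if
\[
\|u-v\|_{L^2L^2}\les\la^{-1/2}a_\la,\qquad\|u-v\|_{L^1L^\infty}\les\ep\la^{-1/12}.
\]
A \emph{transverse wave} is a tensor $\Theta=\sum_\si(m^\si\Pi^g)(G,D)\psi^\si_\la$ with scalar symbols $m^\si$.

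\begin{lemma}\label{wave}
For $\la\ge2$,
\begin{equation}\label{rep}
k_\la\simeq\tfrac12\sum_\si\Pi^g\psi_\la^\si,\qquad\pr_ag_\la\simeq\sum_\si\frac{\si D_a}{|D|_g}\Pi^g\psi^\si_\la.
\end{equation}
For $u\in\UU$ we have $(F(G)u)_\la\simeq F(G)u_\la$. Each of $\la F(G)_\la$ and $\pr_{t,x}F(G)_\la$ is $\simeq\pr_gF(G)\cdot\Theta$ for a transverse wave $\Theta$ independent of $F$.
\end{lemma}
\begin{proof}
By \eqref{bern}, $Y_\la\simeq0$ for $Y\in\YY$. By Bernstein's inequality, $\la^{-1}r\simeq0$ for $r$ as in Lemma \ref{prod}. By \eqref{coef}, for $u\in\UU$ and a coefficient $A$,
\[
(A-A_{\ll\la})u_\la\simeq0,\qquad(S_zA-A)u_\la\simeq0,
\]
the latter with a constant $\les\langle\la z\rangle$. This proves the claim about $(F(G)u)_\la$. By the kernel representation it also shows that, modulo $\simeq$, operators $m(G,D)$ at frequency $\la$ compose by multiplying their symbols.

Now \eqref{div} and Lemma \ref{good} give $g^{ab}\pr_a(g_\la)_{bc}\simeq0$ and $\la^{-1}g^{ab}\pr_a(k_\la)_{bc}\simeq0$. The tensor $\Theta-\Pi^g(\xi)\Theta$ is a linear function of $g^{ab}\xi_a\Theta_{bc}$. Hence $k_\la\simeq\Pi^g\sk$ and $\la g_\la\simeq\la\Pi^g\sh$. Also $\sk=\frac12\sum_\si\psi_\la^\si$ and $|D|_g\sh\simeq\Lambda\sh=-i\sum_\si\si\psi_\la^\si$. This proves \eqref{rep}. The last claim follows from the chain rule, from $\pr_{t,x}(n,\beta)\in\YY$, and from $\pr_tg_\la\simeq-2nk_\la+\beta\cdot\pr g_\la$.
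\end{proof}

\subsection{The equation for $\psi_\la$}
Let $p^\si(G,\xi)=\si n|\xi|_g-\beta\cdot\xi$, so that $p^{-\si}(\xi)=-p^\si(-\xi)$. Let $\la\ge2^{10}$, $A^{ab}=ng^{ab}$ and $\pr_t^\flat=\pr_t-\beta_{\ll\la}\cdot\pr$. We write $R$ for any function of frequency $\sim\la$ with
\[
\|R\|_{L^1L^2}\les\ep a_\la,\qquad\|R\|_{L^2L^2}\les\ep\la^{1/3}a_\la.
\]

\begin{proposition}\label{half}
We have $\pr_t\psi_\la^++ip^+_{\ll\la}(x,D)\psi_\la^+=\NN_1+\dots+\NN_5+R$, where
\begin{gather*}
\NN_1=M(nQ),\qquad\NN_2=-\tfrac12M\big((A^{ab}-A^{ab}_{\ll\la})\pr_a\pr_bg\big),\\
\NN_3=-\tfrac12[M,A^{ab}_{\ll\la}]\pr_a\pr_bg,\qquad\NN_4=\tfrac i2(\pr_t^\flat\ell)(x,D)\sh,\\
\NN_5=-\tfrac12n_{\ll\la}\big(\Lambda^2-(\ell^2)(x,D)\big)\sh.
\end{gather*}
\end{proposition}
\begin{proof}
The operator $M$ annihilates all tensors $\pr_{(i}X_{j)}$. By Lemmas \ref{prod} and \ref{good}, $ME=R$ and
\[
P_\la(g_{a(i}\pr_{j)}\beta^a)=\pr_{(j}\big((g_{i)a})_{\ll\la}\beta^a_\la\big)+\la^{-1}R.
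\]
So \eqref{eqg}, \eqref{eqk} and Lemma \ref{prod}(2) give
\[
\pr_t^\flat\sh=-2n_{\ll\la}\sk+\la^{-1}R,\qquad\pr_t^\flat\sk=-\tfrac12A^{ab}_{\ll\la}\pr_a\pr_b\sh+\NN_1+\NN_2+\NN_3+R.
\]
The terms $[\Lambda,n_{\ll\la}]\sk$ and $[\Lambda,\beta_{\ll\la}]\pr\sh$ are of type $R$, because $\pr n,\pr\beta\in\YY$. Therefore
\[
(\pr_t^\flat+in_{\ll\la}\Lambda)\psi^+_\la=\tfrac12\big(A^{ab}_{\ll\la}\xi_a\xi_b-n_{\ll\la}\ell^2\big)(x,D)\sh+\sum_i\NN_i+R.
\]
For coefficients $A,A'$, with $K$ the kernel of the projection, we use the identity of \cite{CET}:
\[
(AA')_{\ll\la}-A_{\ll\la}A'_{\ll\la}=\int K(z)(S_zA-A)(S_zA'-A')\,dz-(A-A_{\ll\la})(A'-A'_{\ll\la}).
\]
By \eqref{coef} this is $O(\ep\la^{-4/3})$ in $L^1L^\infty$ and $O(\ep\la^{-2/3})$ in $L^2L^\infty$. Thus the first term on the right above is of type $R$. For the same reason $n_{\ll\la}\ell$ may be replaced by $(n|\xi|_g)_{\ll\la}$.
\end{proof}

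We split each $\NN_i$ into pieces with two dyadic factors. In $\NN_1$ we write the terms of $nQ$ as $(F(G)u)v$ and decompose $F(G)u$ and $v$. In $\NN_2$ and $\NN_3$ we decompose $A$ and $g$. In $\NN_4$ we decompose $\ell$, and in $\NN_5$ the copy of $\ell$ which acts first; the other factor is then $\sh$. A piece with frequencies $\mu\le\mu'$ vanishes unless $\mu'\sim\la$ or $\mu\sim\mu'\gtrsim\la$. Its $L^2L^2$ norm is $\les\ep\mu^{1/3}a_{\mu'}$. Summing, and conjugating for $\si=-$, we get
\begin{equation}\label{crude}
\|\pr_t\psi^\si_\la+ip^\si_{\ll\la}(x,D)\psi^\si_\la\|_{L^2L^2}\les\ep\la^{1/3}a_\la.
\end{equation}
For $\nu\le2^{-10}\la$ let $\mathcal L$ be the sum of the pieces with $\mu\le\nu$. Then
\begin{equation}\label{split}
\pr_t\psi^\si_\la+ip^\si_{\le\nu}(x,D)\psi^\si_\la=\mathcal L+\HH^\si_{\la,\nu},\qquad\|\mathcal L\|_{L^2L^2}\les\ep\nu^{1/3}a_\la.
\end{equation}
Here $\HH^\si_{\la,\nu}$ consists of $R$, the pieces with $\mu>\nu$, and the terms $-ip^\si_\mu(x,D)\psi^\si_\la$ with $\nu<\mu\le2^{-10}\la$.

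\section{The null structure}\label{sec:null}

Fix $\ga=10^{-3}$ and $J=10^3$. The sign $\iint$ denotes the integral over $[0,t]\times\R^3$, for any $t\le T^*$. For weights we use the norms
\[
\|f\|_\om=\|f\|_{L^\infty L^\infty}+\om^{-2/3+2\ga}\|\pr_{t,x}f\|_{L^2L^\infty}.
\]
Given three signs $\si_a$ and frequencies $\xi_a$, with $\hat\xi=\xi/|\xi|$, put
\[
d=(\si_1\hat\xi_1-\si_2\hat\xi_2,\ \si_2\hat\xi_2-\si_3\hat\xi_3)\in\R^6.
\]
A symbol is \emph{null} if it vanishes to second order on $\{d=0\}$. This set does not depend on the metric, nor on the order of the three entries.

\begin{definition}\label{defA}
Let $\cA$ be the least constant such that
\begin{equation}\label{tri}
\Big|\iint f\,(d_id_{i'})(D)(u_1,u_2,u_3)\Big|\le\cA\,\om^{-\ga}\varrho^J\|f\|_\om\,a_{\la_2}a_{\la_3}
\end{equation}
whenever $2\le\om=\la_1\le\la_2\le\la_3$ and $u_a$ is a component of $S_{y_a}\psi^{\si_a}_{\la_a}$. Here $f$, $t$, $i$, $i'$, $\si_a$, $y_a$ are arbitrary, and $\varrho=1+\om^{-1/6-\ga}\sum_a\la_a|y_a|$.
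\end{definition}

The constant $\cA$ is finite. Indeed H\"older's inequality bounds the left side by a multiple of $\|f\|_\om\|u_1\|_{L^1L^\infty}a_{\la_2}a_{\la_3}$, and the solution is regular. In section \ref{sec:tri} we show that $\cA\les\ep$.

\begin{lemma}\label{nullexp}
Let $w_a\simeq\sum_\si m_a^\si(G,D)S_{y_a}\psi^\si_{\la_a}$, where $w_a$ obeys the bounds of $\psi_{\la_a}$. Let $c$ be a symbol such that $c\,m_1^{\si_1}m_2^{\si_2}m_3^{\si_3}$ is null for all signs. Then $\iint f\,c(G,D)(w_1,w_2,w_3)$ obeys \eqref{tri}, with $\cA$ replaced by a multiple of $\ep+\cA$.
\end{lemma}
\begin{proof}
In the kernel representation, replace each $w_a$ by its expression in half-waves, and evaluate all coefficients at $G(x)$. By the definition of $\simeq$, the cost relative to $\|f\|_\om a_{\la_2}a_{\la_3}$ is $\ep\om^{-1/12}+\ep\om^{1/3}\la_2^{-1/2}$. By Taylor's formula the resulting symbol is $\sum d_id_{i'}m_{ii'}$, with symbols $m_{ii'}$. Expand these in Fourier series in $\sG$ and replace $e^{il\cdot G}$ by $(e^{il\cdot G})_{\le\om}$, at a cost $\ep\om^{-2/3}\cdot\ep\om^{1/3}$. The new factor is an admissible weight by Lemma \ref{good}. The remaining multipliers are rapidly convergent averages of translations, so \eqref{tri} applies.
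\end{proof}

The next proposition is where the structure of the Einstein equations enters.

\begin{proposition}\label{pair}
Let $\la_2\sim\la_3\sim\la$ and $\nu\le2^{-10}\min(\la_2,\la_3)$, and let $f$ have spatial frequency at most $\nu$. Let $u_2,u_3$ be components of $S_y\psi^\si_{\la_2}$ and $\psi^{-\si}_{\la_3}$. Let $\HH_2,\HH_3$ be the same components of $S_y\HH^\si_{\la_2,\nu}$ and $\HH^{-\si}_{\la_3,\nu}$. Then
\[
\Big|\iint f(\HH_2u_3+u_2\HH_3)\Big|\les(\ep+\cA)\|f\|_\nu\,\langle\la y\rangle\big(1+\nu^{-1/6-\ga}\la|y|\big)^Ja_\la^2.
\]
\end{proposition}
\begin{proof}
The terms $R$ are bounded directly. We reduce the others to Lemma \ref{nullexp}. The lowest frequency $\om$ will always be $\gtrsim\nu$, so that $\|f\|_\om\les\|f\|_\nu$ and $\varrho\les1+\nu^{-1/6-\ga}\la|y|$. The resulting bounds are summable, because of the factor $\om^{-\ga}$ and, for high-high pieces, by \eqref{env}.

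We use one observation repeatedly. Let $\Theta$ be a transverse wave with frequency variable $\xi_a$, and raise its indices with $g$. Contracting $\Theta$ with another frequency $\xi_b$ gives a symbol which vanishes on $\{d=0\}$. Hence two such contractions give a null symbol.

\emph{The terms $\NN_i$.} After a translation, each piece is integrated against $fv$, with $v$ a translate of a half-wave. In $\NN_1$ and $\NN_2$ we transpose $M$ onto $v$. The commutator with $f$ costs
\[
\la^{-1}\|\pr f\|_{L^2L^\infty}\,\ep\la^{1/3}a_\la^2\les\ep\|f\|_\nu a_\la^2.
\]
The free indices of $\NN_1$ are now contracted with $\Pi(\xi_3)$, which annihilates $\xi_1$ and $\xi_2$ on $\{d=0\}$. Insert \eqref{rep} in \eqref{Q}. With $e_a=\si_a\xi_a/|\xi_a|_g$, the first line of \eqref{Q} has the null factor
\[
\tfrac12\langle e_1,e_2\rangle_g-\tfrac12=-\tfrac14|e_1-e_2|_g^2.
\]
In each term of the second line, each of the two derivatives is contracted either with the other transverse wave or with $\Pi(\xi_3)$. So these terms are null.

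In $\NN_2$ and $\NN_3$, Lemma \ref{wave} replaces $A^{ab}_\mu$ by $-\mu^{-1}n\Theta^{ab}$, which is contracted with $\pr_a\pr_bg_{\mu'}$. The symbols are bounded: in $\NN_2$ because $\mu'\les\mu$, and in $\NN_3$ because $M(\xi_1+\xi_2)-M(\xi_2)$ is $\mu/\la$ times a symbol.

In $\NN_4$ and $\NN_5$, Lemma \ref{wave} produces the null factor
\begin{equation}\label{dp}
\pr_g|\xi_2|_g\cdot\Theta=-\frac{\Theta^{ab}\xi_{2a}\xi_{2b}}{2|\xi_2|_g}.
\end{equation}
In $\NN_5$ it is multiplied by $\mu^{-1}n_{\ll\la}\big(\ell(x,\xi_1+\xi_2)-\ell(x,\xi_2)\big)$, which has size one. The undecomposed coefficients in these two terms may be replaced by their untruncated values, at a total cost $\ep\la^{-1/3}\|f\|_\nu a_\la^2$. Lemma \ref{nullexp} then applies.

\emph{The terms $p_\mu$.} Boundedly many $\mu\sim\la$ occur in only one of $\HH_2,\HH_3$. They are null by \eqref{dp}, since $\pr_gp^\si=\si n\pr_g|\xi|_g$. For the other $\mu$, write $p_\mu=p^\si_\mu$, and let $p^R_\mu$ be its right quantization. As $p^{-\si}(\xi)=-p^\si(-\xi)$, transposition shows that their contribution is $-i$ times
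\[
\iint u_3\Big\{f\big(p_\mu(x-y,D)-p_\mu(x,D)\big)u_2+f\big(p_\mu(x,D)-p_\mu^R\big)u_2+[f,p^R_\mu]u_2\Big\}.
\]
The first difference equals $-\int_0^1y\cdot\pr p_\mu(x-t'y,D)\,dt'$. After translation by $t'y$ it is $\la|y|$ times a null expression, by \eqref{dp}. For the second, Lemma \ref{wave} and $\Theta^{ab}\xi_{1a}=0$ give the symbol
\[
\frac{\si n}{2\mu}\,\Theta^{ab}\xi_{2a}\xi_{2b}\big(|\xi_1+\xi_2|_g^{-1}-|\xi_2|_g^{-1}\big),
\]
which is bounded and null. The third term is $\les\|\pr f\|_{L^2L^\infty}\ep\mu^{-2/3}a_\la^2$, and its sum over $\mu>\nu$ is $\les\ep\|f\|_\nu a_\la^2$.
\end{proof}

\section{The trilinear estimate}\label{sec:tri}

\subsection{Bilinear operators on sectors}
Let $\om\le\la$ and $\om^{-1}\le\theta\le1$. Let $\mathcal B$ be the class of sums $c(\xi_1,\xi_2)=\sum_\vt\sum_\Omega c_{\vt,\Omega}$ of the following kind. The dyadic number $\vt$ runs over $[\theta,1]$, and $\Omega$ over a $\vt$-separated set of unit vectors. On the support of $c_{\vt,\Omega}$, the vectors $\xi_1,\xi_2,\xi_1+\xi_2$ have sizes $\sim\om,\la,\la$ and make angles $O(\vt)$ with $\pm\Omega$. Finally, $c_{\vt,\Omega}$ has bounded derivatives of all orders in the variables $(\eta,\zeta)$ defined by
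\begin{equation}\label{resc}
\xi_1=\om(\eta_1\Omega+\vt\zeta_1),\qquad\xi_2=\la(\eta_2\Omega+\vt\zeta_2),\qquad\zeta_a\perp\Omega.
\end{equation}
Let $B[c]$ be the bilinear operator with symbol $c$.

\begin{lemma}\label{bil}
Let $c\in\mathcal B$, $B=B[c]$ and $L=\log(2\om)\|u\|_{L^\infty}\|v\|_{L^2}$. Then
\begin{gather}
\|B(u,v)\|_{L^2}\les L,\label{B1}\\
\la\|B(u,Av)-AB(u,v)\|_{L^2}+\om\|B(Au,v)-AB(u,v)\|_{L^2}\les\theta^{-1}\|\pr A\|_{L^\infty}L.\label{B2}
\end{gather}
Moreover $B(u,v)=\int(c_z(D)u)\,S_zv\,dz$, where
\begin{equation}\label{B3}
\|c_z(D)u\|_{L^\infty}\le\theta^{-1}\om^{3/2}\mathsf K(z)\|u\|_{L^2},\qquad\int\mathsf K(z)(1+\theta\la|z|)^{J+1}dz\les1.
\end{equation}
\end{lemma}
\begin{proof}
The kernel of $c_{\vt,\Omega}$ is dominated by $K_1(z_1)K_2(z_2)$. Here $K_1$ is an $L^1$-normalized, rapidly decreasing bump adapted to a box of sides $\om^{-1},(\vt\om)^{-1},(\vt\om)^{-1}$, and $K_2$ is the same with $\la$ in place of $\om$. For fixed $\vt$, the frequency sectors of the inputs $v$ have bounded overlap, and so do those of the outputs. This proves \eqref{B1}.

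For the first commutator, fix $\vt$ and split $A$ at a small multiple of the frequency $\vt\la$. The high part is $O((\vt\la)^{-1}\|\pr A\|_{L^\infty})$, and we argue as for \eqref{B1}. The low part enlarges the sectors only by a bounded factor. So orthogonality persists, and we use $|A(x-z_2)-A(x)|\le|z_2|\|\pr A\|_{L^\infty}$ on each sector. For the second commutator split at $\vt\om$ instead.

Finally let $c_z$ be the inverse Fourier transform of $c$ in $\xi_2$. The contribution of $c_{\vt,\Omega}$ is bounded by $K_2(z)$ and supported on a set of $\xi_1$ of measure $O(\vt^2\om^3)$. Apply the Cauchy--Schwarz inequality, and sum over the $O(\vt^{-2})$ sectors and then over $\vt$.
\end{proof}

\subsection{The normal form}
\begin{proposition}\label{trilinear}
We have $\cA\les\ep$.
\end{proposition}
\begin{proof}
Consider the form in \eqref{tri} with $\|f\|_\om=1$. In the error bounds below we omit the factors $a_{\la_2}a_{\la_3}$ and $\log\om$. Thus an error $O(\ep\om^{-2\ga})$ is acceptable.

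\emph{Step 1: reductions.} H\"older's inequality gives the bound $\ep\om^{1/3}$. This suffices if $\om$ is bounded or $\varrho\ge\om^\ga$. So we assume that $\om$ is large and, after a translation, that
\[
y_3=0,\qquad\la_a|y_a|\les\om^{1/6+2\ga}.
\]
Replacing $f$ by $f_{\le\om}$ costs $\om^{-1}\om^{2/3-2\ga}\ep\om^{1/3}=\ep\om^{-2\ga}$. The form then vanishes unless $\la_3\sim\la_2=:\la$. Now transpose the multipliers which act on $u_3$ and commute them past $f$, at the same cost. We are left with
\[
\iint f\,B[q](u_1,u_2)\,u_3,\qquad q=\varphi\,d_id_{i'},\qquad\xi_3=-\xi_1-\xi_2,
\]
where $\varphi$ is a smooth cutoff to $|\xi_a|\sim\la_a$, $a=1,2,3$.

\emph{Step 2: angular decomposition.} Put $\alpha_a=\si_a|\xi_a|_g$, $e_a=\xi_a/\alpha_a$ and $\Phi=\sum_a\alpha_a$. Then $\sum_ap^{\si_a}(\sG,\xi_a)=n\Phi$. Taking the scalar product of $\sum_a\alpha_ae_a=0$ with $e_b$ gives
\begin{equation}\label{res}
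\Phi=\tfrac12\sum_{a\ne b}\alpha_a|e_a-e_b|_g^2,\qquad b=1,2,3.
\end{equation}
So $\Phi$ vanishes to second order on $\{d=0\}$. Choosing $b$ so that the other two signs agree, we also get $|\Phi|\gtrsim\om|d|^2$. Let $\rho=\la$ if $\si_2=\si_3$, and $\rho=\om$ otherwise. Then $\Phi/\rho$ is a symbol in $(\xi_1,\xi_2)$ and $|\Phi|\gtrsim\rho|d|^2$. Indeed, if $\si_2=\si_3$ and $\la\gg\om$, then $|\Phi|\sim\la$.

Let $\theta\sim\om^{-1/6-\ga}$ be dyadic. Split $q=q_<+q_>$ smoothly, into the parts where $|d|\les\theta$ and $|d|\gtrsim\theta$, and set $b=q_>/(n\Phi)$. We claim that
\[
\theta^{-2}q_<\in\mathcal B,\qquad\rho\,b\in\mathcal B,
\]
the latter together with all derivatives in $\sG$. To see this, localize to $|d|\sim\vt$ (to $|d|\les\theta$ for $q_<$) and to $\hat\xi_2$ within $\vt$ of $\Omega$. For $\vt\sim1$ there is nothing to prove. For small $\vt$ use the variables \eqref{resc}. At $\zeta=0$ the three frequencies are collinear, and $d=0$ there since $d$ is small. By Taylor's formula, $d/\vt$ and $\Phi/(\rho\vt^2)$ have bounded derivatives in $(\sG,\eta,\zeta)$. The second is bounded away from zero where $|d|\sim\vt$. The claim follows.

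By \eqref{B1}, the contribution of $q_<$ is $\les\theta^2\ep\om^{1/3}\les\ep\om^{-2\ga}$.

\emph{Step 3: the correction.} Expand $b=\sum_le^{il\cdot\sG}b_l$ and $p^\si=\sum_je^{ij\cdot\sG}p_j^\si$. Put $f_l=f\,(e^{il\cdot G})_{\le\om}$ and
\[
\CC(t)=\sum_l\int_{\R^3}f_l\,B[b_l](u_1,u_2)\,u_3\,dx.
\]
Let $\nu\sim\om^{3/2-12\ga}$ be dyadic. We call the case $\si_2=-\si_3$, $\nu\le2^{-10}\la$ \emph{separated}. We write
\[
\pr_tu_a=-i\sum_jA^{(a)}_jp_j^{\si_a}(D)u_a+r_a+\HH_a.
\]
In the separated case, for $a=2,3$, this is \eqref{split}, with $A_j^{(a)}=S_{y_a}(e^{ij\cdot G})_{\le\nu}$. In all other instances it is \eqref{crude}, with $A_j^{(a)}=S_{y_a}(e^{ij\cdot G})_{\ll\la_a}$ and $\HH_a=0$. Put $\nu_*=\nu$ in the separated case and $\nu_*=\la$ otherwise. Then, for $a=2,3$,
\[
\|r_a\|_{L^2L^2}\les\ep\nu_*^{1/3}a_\la,\qquad\|\pr A_j^{(a)}\|_{L^2L^\infty}\les\ep\nu_*^{1/3},\qquad\rho^{-1}\nu_*^{1/3}\les\om^{-1/2-4\ga}.
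\]
Bernstein's inequality gives $\|r_1\|_{L^2L^\infty}\les\ep\om^{11/12}$. We now compute $\CC(t)-\CC(0)=\int_0^t\CC'$ using Lemma \ref{bil}.

\begin{enumerate}
\item[(a)] By \eqref{bern}, $|\CC|\les\ep\om^{-5/12}$. The term with $\pr_tf_l$ is $\les\om^{2/3-2\ga}\om^{-1}\ep\om^{1/3}$. The term with $r_1$ is $\les\ep\om^{-1/12}$. Those with $r_2,r_3$ are $\les\rho^{-1}\nu_*^{1/3}\ep\om^{1/3}$.

\item[(b)] We take $A^{(1)}_j$ out of $B[b_l]$ by \eqref{B2}, and replace it by $e^{ij\cdot G}$ using \eqref{coef}. The cost is
\[
(\theta^{-1}+\om|y_1|)\,\om^{-2/3}\,\ep\om^{1/3}\les\ep\om^{-1/6+2\ga}.
\]

\item[(c)] We take $A^{(2)}_j$ out of $B[b_l]$ and replace it by $A^{(3)}_j$. The cost is
\[
(\theta^{-1}+\la|y_2|)\,\rho^{-1}\nu_*^{1/3}\,\ep\om^{1/3}\les\ep\om^{-2\ga}.
\]

\item[(d)] We transpose $p_j^{\si_3}(D)$ off $u_3$ and commute it past $f_lA^{(3)}_j$. The cost is
\[
(\om^{2/3-2\ga}+\nu_*^{1/3})\,\rho^{-1}\ep\om^{1/3}\les\ep\om^{-2\ga}.
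\]

\item[(e)] The terms from (c) and (d) now have the common coefficient $f_lA_j^{(3)}$ and the symbol $b_l\big(p_j^{\si_2}(\xi_2)+p_j^{\si_3}(\xi_3)\big)$. The bracket is $\rho$ times a symbol, because $p_j^{-\si}(\xi)=-p_j^\si(-\xi)$. So the product lies in $\mathcal B$, as does $b_lp_j^{\si_1}(\xi_1)$. We may therefore replace $A^{(3)}_j$ by $e^{ij\cdot G}$ and $f_l$ by $fe^{il\cdot G}$, at a cost $\om^{-2/3}\ep\om^{1/3}$.
\end{enumerate}
After summation in $j$ and $l$ the symbol becomes $-ib\,n\Phi=-iq_>$. Hence, up to acceptable errors,
\begin{equation}\label{left}
i\iint fB[q_>](u_1,u_2)u_3=\sum_l\iint f_l\big\{B[b_l](u_1,\HH_2)u_3+B[b_l](u_1,u_2)\HH_3\big\}.
\end{equation}
The right side is zero except in the separated case.

\emph{Step 4: the separated case.} By \eqref{B3}, each term on the right of \eqref{left} equals
\[
\int dz\iint f_{l,z}\,(S_z\HH_2\,u_3+S_zu_2\,\HH_3),\qquad f_{l,z}=f_l\,(b_l)_z(D)u_1.
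\]
The weight $f_{l,z}$ has frequency $O(\om)$, which is less than $\nu$. By \eqref{crude}, $\|\pr_{t,x}u_1\|_{L^2L^2}\les\om a_\om$. Thus \eqref{B3} gives, with rapid decay in $l$,
\[
\|f_{l,z}\|_\nu\les\theta^{-1}\om^{1/2}a_\om\big(1+\om\nu^{-2/3+2\ga}\big)\mathsf K(z)\les\ep\,\om^{-1/4+12\ga}\,\mathsf K(z).
\]
We apply Proposition \ref{pair} with $y=y_2+z$. Here
\[
\la|y|\les\om^{1/6+2\ga}(1+\theta\la|z|),\qquad\nu^{1/6+\ga}\ge\om^{1/6+2\ga}.
\]
Integrating in $z$, we bound the right side of \eqref{left} by $\ep(\ep+\cA)\om^{-1/12+14\ga}$.

Altogether $\cA\les\ep+\ep\cA$. Since $\cA$ is finite and $\ep$ is small, $\cA\les\ep$.
\end{proof}

\section{Proof of Proposition \ref{imp2}}

For $\la\le2^{10}$, Lemma \ref{prod} shows that $\pr_tU_\la$ is a fixed bounded multiplier applied to $U_\la$, plus $O_{L^2}(\ep a_\la)$. Gronwall's inequality gives the claim.

Let $\la>2^{10}$. Differentiate $\|\psi^+_\la\|_{L^2}^2=\int\psi_\la^+\cdot\psi_\la^-$ in time, using \eqref{split} with $\nu=1$. The terms with $p^\pm_{\le1}$ cancel up to a commutator, and contribute $O(\ep a_\la^2)$. So do the terms $\mathcal L$. For the terms $\HH$ use Proposition \ref{pair} with $f=1$, $y=0$, and Proposition \ref{trilinear}. We find
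\[
\|\psi^+_\la(t)\|_{L^2}^2\le\|\psi^+_\la(0)\|_{L^2}^2+O(\ep a_\la^2)\le Ca_\la^2.
\]
Taking real and imaginary parts, $\|\sk\|_{L^2}+\la\|\sh\|_{L^2}\le Ca_\la$.

It remains to bound the longitudinal parts. Write $g_\la=\sh+\pr_{(i}X_{j)}$ and $k_\la=\sk+\pr_{(i}X'_{j)}$. By \eqref{div} and Lemma \ref{prod},
\begin{align*}
\Delta X_j&=2V_\la^j+\pr_j\operatorname{tr}_\delta\sh+O_{L^2}(\ep a_\la),\\
\Delta X'_j+\pr_j\pr_iX'_i&=2\pr_j\tau_\la+O_{L^2}(\ep\la a_\la).
\end{align*}
Both systems are elliptic, and $\|(\tau,V)_\la\|_{L^2}\le Ca_\la$ by Lemma \ref{good}. Hence $\|U_\la\|_{L^2}\le Ca_\la$. \qed

\section{Propagation of regularity}

We prove Proposition \ref{reg}. Constants may now depend on the data and on $m\ge2$. By \eqref{env} with $s'=11/4$ and Lemma \ref{good}, $\pr_{t,x}G$ and $k$ are bounded in $L^\infty$. The usual product and commutator estimates then show that the source in \eqref{duh} satisfies $\sum_\la\la^{2m}\|r\|^2_{L^2}\les\|U\|^2_{H^m}$. Therefore
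\[
\int_0^t\|Z\|_{H^{m+1}}^2\les\|Z(0)\|_{H^{m+1/2}}^2+\int_0^t\|U\|_{H^m}^2.
\]
By \eqref{eqg} and \eqref{eqk}, the energy
\[
\mathcal E_m=\sum_{|\alpha|\le m}\int4|\pr^\alpha k|^2+g^{ab}\pr_a\pr^\alpha g\cdot\pr_b\pr^\alpha g\sim\|U\|^2_{H^m}
\]
satisfies $\mathcal E_m'\les\mathcal E_m+\|Z\|_{H^{m+1}}^2$. Gronwall's inequality concludes the proof. \qed

\appendix
\section{Proof of Lemma \ref{ext} and Corollary \ref{rough}}

For maximal $H^2$ data an extension theorem is due to Czimek \cite{Cz1}. We follow the method of conic solution operators of Mao and Tao \cite{MT}; see also \cite{MOT}.

Let $X^{s'}$ be the space of $u=(h,k)$ with $h\in L^6$ and $(\pr h,k)\in H^{s'-1}$. Let $Y^{s'}=\dot H^{-1}\cap H^{s'-2}$. Write the left side of \eqref{const}, for $g=\delta+h$, as $\CC(u)=\CC_1u+\CC_2(u)$, with
\[
\CC_1u=\big(\pr_i\pr_j(h_{ij}-\delta_{ij}\operatorname{tr}_\delta h),\ \pr_i(k_{ij}-\delta_{ij}\operatorname{tr}_\delta k)\big).
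\]
The map $\CC_2$ is a sum of terms $\pr(F(h)hU)$ and $F(h)UU$. By Sobolev multiplication and $L^{6/5}\subset\dot H^{-1}$, it is smooth from a neighborhood of $0$ in $X^s$ to $Y^s$. Also $\|\CC_2(u)\|_{Y^{s'}}\les\|u\|_{X^s}\|u\|_{X^{s'}}$ for $s\le s'<3$.

Let $\kappa$ be smooth on $\mathbb S^2$ with integral one. Put
\[
v^i=\kappa(\hat x)\frac{x^i}{|x|^3},\qquad K^{ij}=x^jv^i,\qquad L^{ij}_l=v^i\delta^j_l+v^j\delta^i_l-\pr_lK^{ij}.
\]
Then $\pr_iv^i=\delta_0$ and $\pr_iK^{ij}=v^j$. Hence $\pr_i\pr_jK^{ij}=\delta_0$ and $\pr_iL^{ij}_l=\delta^j_l\delta_0$. The kernels $K,L$ are symmetric in $i,j$. Their Fourier transforms are smooth away from $0$ and homogeneous of degrees $-2$ and $-1$. So they define a right inverse $\mathcal S_\kappa:Y^{s'}\to X^{s'}$ of $\CC_1$.

Take a finite smooth partition of unity $(\chi_a)$ on $\R^3$. One function is supported in the unit ball. Each of the others is homogeneous for large $x$ and supported within angle $\pi/8$ of a direction $\Omega_a$. Take $\kappa_a$ supported within $\pi/8$ of $\Omega_a$, and put $\mathcal Sf=\sum_a\mathcal S_{\kappa_a}(\chi_af)$. By Hardy's inequality this is again a bounded right inverse. It preserves the property of vanishing on $\{|x|<3/2\}$, since $|x+z|\ge|x|$ when $x\cdot z\ge0$.

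Let $\bar u$ be the given data, multiplied by a cutoff which is supported in $\mathbb B$ and equal to $1$ on $\{|x|<3/2\}$. By the contraction principle,
\begin{equation}\label{fix}
f=-\CC_1\bar u-\CC_2(\bar u+\mathcal Sf)
\end{equation}
has a unique small solution in $Y^s$, and $\|f\|_{Y^s}\les\|\CC(\bar u)\|_{Y^s}$. The iteration preserves vanishing on $\{|x|<3/2\}$. So $\bar u+\mathcal Sf$ solves \eqref{const} and extends the data. If $\bar u$ is smooth, then $S_y\bar u$ and $S_y\mathcal SS_{-y}$ depend smoothly on $y$. By the implicit function theorem so does $S_yf\in Y^s$; this is Angenent's parameter trick \cite{Ang}. Thus the extension is regular. The $X^{s'}$ bound follows from \eqref{fix} by absorption. This proves Lemma \ref{ext}.

Now let the data be as in Corollary \ref{rough}. After a linear change of coordinates and a rescaling they are small on $\mathbb B$. The construction above extends them to a small solution $u\in X^s$ of \eqref{const}. Solving \eqref{fix} with $\bar u=P_{\le\la}u$ gives regular data which converge to $u$ in $X^s$ as $\la\to\infty$. Apply Theorem \ref{main3} to them.

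Their envelopes converge, so by \eqref{boot} the high frequency tails of the solutions are uniformly small in $L^\infty H^{s-1}$. Each dyadic piece of $U$ is uniformly Lipschitz in time with values in $L^2$. By the Arzel\`a--Ascoli theorem and \eqref{gauge}, a subsequence of $(G,k)$ converges in $C_t(H^s_{loc}\times H^{s-1}_{loc})$. This suffices to pass to the limit in \eqref{const}, \eqref{eqg} and \eqref{eqk}. \qed

\end{document}
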